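\documentclass[11pt,reqno]{amsproc}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\jk}{\langle k\rangle}
\newcommand{\bt}{\bar t}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
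\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\erf}{erf}

\title[Global existence and blowup for the Prandtl equations]{Global existence and finite time blowup for small solutions of the Prandtl boundary layer equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Prandtl equations on the half plane with constant outer flow $\kappa$, for tangentially real-analytic data at distance at most $\eps$ from the error function profile. Ignatova and Vicol proved that these solutions are almost global, and asked whether they are global. We show that the answer is decided by the size of $\eps\log(1/|\kappa|)$. If $|\kappa|\geq\exp(-c/\eps)$, all of them are global. If $|\kappa|\leq\exp(-C/\eps)$, and in particular if $\kappa=0$, some of them break down, at a time between $\exp(c/\eps)$ and $\exp(C/\eps)$.
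\end{abstract}

\maketitle

\section{Introduction}

On the half plane $\HH=\{(x,y)\in\RR^2\colon y>0\}$, the Prandtl equations with a constant outer flow $\kappa\in\RR$ read
\begin{align}
&\p_t u^P-\p_y^2u^P+u^P\p_xu^P+v^P\p_yu^P=0,\qquad \p_xu^P+\p_yv^P=0,\label{eq:P1}\\
&u^P|_{y=0}=v^P|_{y=0}=0,\qquad u^P|_{y=\infty}=\kappa,\qquad u^P|_{t=0}=u_0^P.\label{eq:P2}
\end{align}
With $\jt=1+t$, the shear flow $\kappa\erf(y/\sqrt{4\jt})$ is an exact solution. For a datum $u_0^P$ which vanishes at $y=0$ we set
\[
u_0=u_0^P-\kappa\erf\Big(\frac y2\Big),\qquad g_0=\p_yu_0+\frac y2u_0,\qquad
\|g_0\|_{X_{\tau,1/2}}=\sum_{m\geq0}\|e^{y^2/8}\p_x^mg_0\|_{L^2(\HH)}\,\tau^m\frac{\sqrt{m+1}}{m!}.
\]
Ignatova and Vicol~\cite{IV16} proved that if $\|g_0\|_{X_{2\tau_0,1/2}}\leq\eps\ll1$, with $\tau_0$ in a suitable range, then the solution exists at least until time $\exp(\eps^{-1}/\log\eps^{-1})$. They left open whether it is global, and suggested that this might depend on the relative size of $\kappa$ and $\eps$. Our main result answers this question. We denote by $T_*$ the lifespan of the tangentially analytic solution (cf.~Definition~\ref{def:analytic}).

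\begin{theorem}[\bf The threshold for global existence]\label{thm:main}
There are universal constants $\eps_*,c_*,C_*,a_*>0$ such that the following holds for all $\eps\in(0,\eps_*]$ and $\kappa\in\RR$.
\begin{itemize}
\item[(i)] If $\|g_0\|_{X_{2,1/2}}\leq\eps$, then \eqref{eq:P1}--\eqref{eq:P2} has a unique analytic solution, and $T_*\geq\exp(c_*/\eps)$.
\item[(ii)] If in addition $|\kappa|\geq\exp(-c_*/\eps)$, then $T_*=\infty$, and for all $t\geq0$
\begin{equation}\label{eq:decay}
\Big\|u^P(t)-\kappa\erf\Big(\frac{y}{\sqrt{4\jt}}\Big)\Big\|_{L^\infty(\HH)}\leq\frac{C_*\,\eps}{\jt\,(1+\min\{|\kappa|,1\}\,t)^{1/2}}.
\end{equation}
\item[(iii)] If $|\kappa|\leq\exp(-C_*/\eps)$, then the datum
\begin{equation}\label{eq:datum}
u_0(x,y)=a_*\eps\,(x^3-x)e^{-x^2}\,ye^{-y^2/4}
\end{equation}
obeys $\|g_0\|_{X_{2,1/2}}\leq\eps$, and $T_*\leq\exp(C_*/\eps)$.
\end{itemize}
\end{theorem}

Thus small data are global whenever $\kappa\neq0$, and as $\kappa\to0$ the largest admissible size is comparable to $1/\log(1/|\kappa|)$. For $\kappa=0$ the lifespan $\exp(c_*/\eps)$ is optimal. We do not determine the best values of $c_*$ and $C_*$.

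\begin{remark}[\bf Other radii, and large data]\label{rem:scaling}
The map $u^P\mapsto\tau_0^{-1}u^P(t,\tau_0x,y)$ preserves \eqref{eq:P1}. Hence Theorem~\ref{thm:main} holds in the norm $X_{2\tau_0,1/2}$ for every $\tau_0>0$, with $(\eps,\kappa)$ replaced by $(\eps\tau_0^{-3/2},\kappa/\tau_0)$ and the datum \eqref{eq:datum} rescaled accordingly. A bound of the form (i) can also be extracted from~\cite{IV16} by this scaling, so the new statements are (ii) and (iii). The proof of (ii) also shows that every datum $g_0\in X_{2,1/2}$, however large, gives a global solution once $|\kappa|$ is large enough; see Theorem~\ref{thm:exist} and \eqref{eq:Lambda}.
\end{remark}

Part (iii) follows from a criterion which involves neither analyticity nor symmetry. We call $u^P$ a {\em classical solution} on $[0,T]$ if it is smooth on $(0,T]\times\overline\HH$ and solves \eqref{eq:P1}--\eqref{eq:P2}, if $u^P$ and $\p_yu^P$ are continuous on $[0,T]\times\overline\HH$, and if for some $\mu>0$
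\begin{equation}\label{eq:classical}
\sup_{0<t\leq T,\ x\in\RR}\Big(\|e^{\mu y}(u^P-\kappa)\|_{H^2_y}+\|e^{\mu y}\p_xu^P\|_{L^\infty_y}\Big)<\infty.
\end{equation}

\begin{theorem}[\bf Blowup criterion]\label{thm:blowup}
For every $K\geq1$ there is $C_K\geq1$ with the following property. Let $\eps\in(0,1]$, $T=\exp(C_K/\eps)$ and $-T^{-10}\leq\kappa\leq0$. Put $\Sigma=(-1,0)\times(0,\infty)$, and assume that $U_0=u_0^P-\kappa$ obeys:
\begin{itemize}
\item[(a)] $|U_0|+|\p_yU_0|\leq a(x)e^{-y}$ on $\HH$, where $a\leq1$ and $\int_{-1}^0a\,dx\leq K\eps$;
\item[(b)] $U_0>0$ and $\p_yU_0\geq-K(1+y)U_0$ on $\Sigma$, and $\int_\Sigma U_0\geq\eps/K$;
\item[(c)] $U_0\leq T^{-10}$ on the lines $x=-1$ and $x=0$.
\end{itemize}
Then \eqref{eq:P1}--\eqref{eq:P2} has no classical solution on $[0,T]$.
\end{theorem}

The proof is by contradiction, and does not describe the singularity. We record two consequences for a vanishing outer flow.

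\begin{corollary}[\bf Positive data, and data of zero mean]\label{cor}
Let $\kappa=0$.
\begin{itemize}
\item[(i)] Let $f>0$ be continuous, with $x^{-2}\log f(x)\to-\infty$ as $|x|\to\infty$; for instance $f=\eps e^{-x^4}$. Then no global classical solution has the datum $f(x)ye^{-y^2/4}$.
\item[(ii)] The datum $\eps(x^3-x)e^{-x^2}(y^3-4y)e^{-y^2/4}$ has zero mean in $y$. For small $\eps>0$ its analytic solution cannot be continued as a classical solution up to time $\exp(C/\eps)$, with $C$ universal.
\end{itemize}
\end{corollary}

\subsection{Local well-posedness and singularities}
For data which are monotone in $y$, local well-posedness goes back to Oleinik~\cite{Ole66}, with energy proofs in~\cite{AWXY15,MW15}. Without monotonicity the linearized problem is ill-posed in Sobolev spaces~\cite{GVD10}. The equations are locally well-posed for analytic data~\cite{SC98,LCS03,KV13}, and for data of Gevrey class $2$ in $x$~\cite{DGV19}. We do not treat Gevrey data here.

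E and Engquist~\cite{EE97} proved blowup for a class of large data with $\kappa=0$. Kukavica, Vicol and Wang~\cite{KVW17} did so for the outer flow of van Dommelen and Shen, and Collot, Ghoul, Ibrahim and Masmoudi~\cite{CGIM22} described a stable blowup profile. All three works study the closed equation for $\p_xu^P$ on a vertical line where $u^P$ vanishes identically. There is no such line when $\kappa\neq0$, or for the data in Corollary~\ref{cor}(i). To our knowledge, blowup away from this setting was previously known only for the inviscid system; see~\cite{CGM19}.

\subsection{The long time behavior}
In the monotone case, global weak solutions were constructed by Xin and Zhang~\cite{XZ04}, and global classical solutions with inflow data by Jia, Lei and Yuan~\cite{JLY26}. The data in Theorem~\ref{thm:main} need not be monotone. For small analytic data, Zhang and Zhang~\cite{ZZ16} obtained the lifespan $\eps^{-4/3}$, which was improved in~\cite{IV16}.

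Paicu and Zhang~\cite{PZ21} state a global existence theorem for small analytic data with $\int_0^\infty u_0\,dy=0$ and an outer flow which is zero or decays in time. Wang, Wang and Zhang~\cite{WWZ24} state its extension to the Gevrey class $2$. Neither covers a constant $\kappa\neq0$. For $\kappa=0$, Corollary~\ref{cor}(ii) contradicts both statements as they are written. The reason is that the proofs (we refer to the arXiv versions) use that the mean in $y$ remains zero, which amounts to $v^P\to0$ as $y\to\infty$. This condition is not part of \eqref{eq:P2}, and the mean is not conserved, since
\[
\p_t\int_0^\infty u^P\,dy=-\p_yu^P|_{y=0}-\p_x\int_0^\infty(u^P)^2\,dy .
\]
We use no result from these two papers.

\subsection{The threshold, and the main ideas of the proof}
The following formal picture motivates the proofs. For $\kappa=0$ a small solution relaxes to the dipole $(4\pi)^{-1/2}m\,\jt^{-3/2}ye^{-y^2/4\jt}$, where $m=\int y\,u^P dy$. Its size $1/t$ just fails to be integrable, as in the critical case of Fujita's problem on the half line~\cite{Fuj66,Lev90}. Inserting the dipole in the equation for $m$ gives the Burgers equation $\p_sm+\frac3{2\pi}m\p_xm=0$ in the variable $s=\log\jt$, so a shock forms at $s\sim1/\eps$. For $\kappa\neq0$ the shear starts to mix the solution at $s\sim\log(1/|\kappa|)$. The outcome depends on which comes first.

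For existence we use the good unknown and the Gaussian weight of~\cite{IV16}, together with an ODE for the analyticity radius, as in~\cite{Che04,KV13,IV16}. The shear term is skew-symmetric, and drops out of the estimates in~\cite{IV16}. We use it to gain time integrability. This is enhanced dissipation~\cite{CKRZ08}, which we obtain from the cross term of hypocoercivity~\cite{Vil09,BCZ17}.

For blowup, the difficulty is that a smooth solution comes with no quantitative bound on $v^P$, so weights in $y$ such as the one defining $m$ are of no use. We work only with integrals of functions of $u^P$ and $\p_yu^P$, in which $v^P$ does not appear. The main point is an explicit functional of this kind (cf.~\eqref{eq:H}) which increases under the heat flow on the half line and equals $m$ on dipoles. It plays a role similar to that of the entropies of Perelman and Ni~\cite{Per02,Ni04}. Hypothesis (c) confines the fluid to a strip, and the entropy then forces the momentum in the strip to decay more slowly than a virial identity allows.

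\subsection*{Organization of the paper}
Section~\ref{sec:setting} introduces the function spaces and restates the existence result. Section~\ref{sec:apriori} contains the a priori estimates, and Section~\ref{sec:exist} the proof of Theorem~\ref{thm:main}(i)--(ii). Theorem~\ref{thm:blowup} is proven in Section~\ref{sec:blowup}, which is independent of Sections~\ref{sec:setting}--\ref{sec:exist}. It is applied in Section~\ref{sec:appl}.

\section{The good unknown, function spaces, and the existence result}\label{sec:setting}

\subsection{Self-similar variables}
Let $s=\log\jt$, $z=y/\jt^{1/2}$ and $\Phi(z)=\erf(z/2)$, and write $u^P=\kappa\Phi(z)+u$. As in~\cite[Section 2]{IV16}, the function $g=\p_yu+\frac y{2\jt}u$ obeys
\[
\p_tg-\p_y^2g+u^P\p_xg+v^P\p_yg+\frac1{\jt}g-\frac1{2\jt}v^Pu=0,\qquad\p_yg|_{y=0}=0,
\]
and this problem is equivalent to \eqref{eq:P1}--\eqref{eq:P2}. Put $g=\jt^{-3/2}h(s,x,z)$. Then $u=\jt^{-1}w$ and $v^P=-\jt^{-1/2}\p_x\psi$, where
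\begin{equation}\label{eq:w}
w=e^{-z^2/4}\int_0^ze^{\bar z^2/4}h\,d\bar z,\qquad\psi=\int_0^zw\,d\bar z.
\end{equation}
The equation becomes
\begin{equation}\label{eq:h}
\p_sh+Ah+\kappa e^s\Phi\,\p_xh=N(h,h),\qquad h|_{s=0}=h_0=g_0.
\end{equation}
Here $A=-\p_z^2-\frac z2\p_z-\frac12$ with the Neumann condition at $z=0$, and
\[
N(h_1,h_2)=-w_2\,\p_xh_1+\p_x\psi_1\,\big(\p_zh_2-\tfrac12w_2\big),
\]
with $w_i,\psi_i$ computed from $h_i$ by \eqref{eq:w}.

\subsection{Function spaces}
Let $\cH=L^2(\RR_+,e^{z^2/4}dz)$, with norm $\|\cdot\|$, and let $\cV=\{h\in\cH\colon\p_zh\in\cH\}$. Integration by parts gives
\begin{equation}\label{eq:hardy}
\|\p_zh\|^2=\|\p_z(e^{z^2/8}h)\|_{L^2}^2+\tfrac14\|h\|^2+\tfrac1{16}\|zh\|^2=\|\p_zh+\tfrac z2h\|^2+\tfrac12\|h\|^2.
\end{equation}
So $\|\p_zh\|$ is a norm on $\cV$ which controls $\|h\|$ and $\|zh\|$, and the embedding $\cV\subset\cH$ is compact. The operator $A$ is self-adjoint on $\cH$, with quadratic form $\|\p_zh\|^2-\frac12\|h\|^2\geq0$.

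Denote by $\hat h(k)$ the Fourier transform in $x$, and let $\jk=1+|k|$ and $I_j=[j,j+1)$. For $\tau\geq0$ define
\begin{gather*}
\|h\|_{\cX_\tau}=\sum_{j\in\mathbb Z}\|e^{\tau\jk}\hat h\|_{L^2(I_j;\cH)},\qquad
\|h\|_{\cY_\tau}=\sum_{j\in\mathbb Z}\|\jk e^{\tau\jk}\hat h\|_{L^2(I_j;\cH)},\\
\|h\|_{\cB_\tau}=\int_\RR e^{\tau\jk}\|\p_z\hat h(k)\|\,dk\leq\|\p_zh\|_{\cX_\tau}.
\end{gather*}
Expanding the exponential gives $\|e^{2|k|}\hat g_0\|_{L^2(\RR;\cH)}\leq\|g_0\|_{X_{2,1/2}}$. By the Cauchy--Schwarz inequality in $j$,
\begin{equation}\label{eq:compare}
\|h_0\|_{\cX_{3/2}}\leq C\|g_0\|_{X_{2,1/2}}.
\end{equation}

\subsection{The existence result}
For $\xi\in\RR$ let $S_\xi(s,s')$, $s\geq s'\geq 0$, be the propagator on $\cH$ of
\begin{equation}\label{eq:mode}
\p_sh+Ah+i\xi e^s\Phi h=0.
\end{equation}
The linear part of \eqref{eq:h} acts on the frequency $k$ by $S_{\kappa k}$.

\begin{definition}[\bf Analytic solutions]\label{def:analytic}
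An analytic solution on $[0,\sigma]$ is a function $h\in C([0,\sigma];\cX_\tau)$ with $\p_zh\in L^2(0,\sigma;\cX_\tau)$, for some $\tau>0$, which satisfies Duhamel's formula for \eqref{eq:h}. The lifespan $T_*$ is the supremum of $e^\sigma-1$ over all $\sigma$ for which such a solution exists.
\end{definition}

The loss of analyticity is governed by
\[
\Gamma(\xi,\sigma)=\sup_{0\leq s'\leq\sigma,\ \|f\|=1}\int_{s'}^\sigma\|\p_zS_\xi(s,s')f\|\,ds,\qquad
\Lambda(\kappa,\sigma)=\sup_{j}\|\Gamma(\kappa k,\sigma)\|_{L^2_k(I_j)}.
\]

\begin{theorem}[\bf Existence and uniqueness]\label{thm:exist}
Analytic solutions are unique. There is a universal $c_0>0$ such that if $\|h_0\|_{\cX_{3/2}}\leq\eps$ and $\eps\Lambda(\kappa,\sigma)\leq c_0$, for some $\eps,\sigma>0$, then an analytic solution exists on $[0,\sigma]$. It obeys
\begin{equation}\label{eq:bounds}
\sup_{[0,\sigma]}\|h\|_{\cX_{5/4}}\leq2\eps,\qquad\int_0^\sigma\|h\|_{\cB_{5/4}}ds\leq2c_0,\qquad\|\p_zh\|_{L^2(0,\sigma;\cX_{5/4})}\leq2\eps\sqrt{1+\sigma}.
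\end{equation}
\end{theorem}

\section{A priori estimates}\label{sec:apriori}

\subsection{Mixing by the shear flow}
Solutions of \eqref{eq:mode} satisfy $\frac12\frac d{ds}\|h\|^2+\|\p_zh\|^2=\frac12\|h\|^2$. By \eqref{eq:hardy}, $S_\xi$ is therefore a contraction, and
\begin{equation}\label{eq:energy}
\int_{s}^{s+\theta}\|\p_zh\|^2\,d\bar s\leq\frac{1+\theta}2\|h(s)\|^2\qquad\text{for all }\theta>0.
\end{equation}

\begin{lemma}[\bf Enhanced dissipation]\label{lem:mix}
For each $\theta\in(0,1]$ we have $\|S_\xi(\theta,0)\|_{\cH\to\cH}\to0$ as $|\xi|\to\infty$.
\end{lemma}

\begin{proof}
Let $h$ solve \eqref{eq:mode} with $\|h(0)\|=1$ and $|\xi|\geq1$. By \eqref{eq:energy} there is $s_1\in(0,\theta/2)$ with $\|\p_zh(s_1)\|^2\leq2/\theta$. Testing the equation with $(A+\frac12)h$ gives
\[
\frac12\frac d{ds}\|\p_zh\|^2+\|Ah\|^2\leq|\xi|e^s|\langle\Phi'h,\p_zh\rangle|\leq C|\xi|\,\|\p_zh\|.
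\]
Hence $\sup_{[s_1,\theta]}\|\p_zh\|^2+\int_{s_1}^\theta\|Ah\|^2ds\leq C_\theta|\xi|$.

Let $D=\Phi\p_z$. Since $\Phi(0)=0$, its adjoint is $D^*=-D-\Phi'-\frac z2\Phi$, and both operators map $\cV$ to $\cH$ boundedly. The commutator of $D$ with $\Phi$ is $\Phi\Phi'$, so
\[
\frac d{ds}\operatorname{Im}\langle Dh,h\rangle=\operatorname{Im}\langle\p_sh,D^*h\rangle+\operatorname{Im}\langle Dh,\p_sh\rangle=-\xi e^s\langle\Phi\Phi'h,h\rangle+O(\|Ah\|\,\|\p_zh\|).
\]
Integrating, and using \eqref{eq:energy}, we get $\int_{s_1}^\theta\langle\Phi\Phi'h,h\rangle ds\leq C_\theta|\xi|^{-1/2}$. Now $\Phi\Phi'>0$ for $z>0$, and $\cV\subset\cH$ is compact. Thus for each $\eta>0$ we have $\|h\|^2\leq\eta\|\p_zh\|^2+C_\eta\langle\Phi\Phi'h,h\rangle$. As $\|h\|$ is nonincreasing,
\[
\frac\theta2\|h(\theta)\|^2\leq\int_{s_1}^\theta\|h\|^2ds\leq\eta+C_{\eta,\theta}|\xi|^{-1/2}.\qedhere
\]
\end{proof}

\begin{lemma}[\bf Bounds for the propagator]\label{lem:prop}
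We have
\begin{gather}
\|S_\xi(s,s')\|_{\cH\to\cH}\leq C\Big(e^{-(s-s')}+\frac1{1+|\xi|e^s}\Big),\label{eq:S}\\
\Lambda(\kappa,\sigma)\leq\min\Big\{\sqrt{\sigma(1+\sigma)},\ C\log\Big(2+\frac1{|\kappa|}\Big)\Big\},\qquad\lim_{|\kappa|\to\infty}\ \sup_{\sigma}\Lambda(\kappa,\sigma)=0.\label{eq:Lambda}
\end{gather}
\end{lemma}

\begin{proof}
Note that $S_\xi(s,s')=S_{\xi e^{s'}}(s-s',0)$. By Lemma~\ref{lem:mix} there is $\xi_\theta$ such that $\|S_\xi(s+\theta,s)\|\leq1/e$ whenever $|\xi|e^s\geq\xi_\theta$. Iterating with $\theta=1$ from the time $\max\{s',\log(\xi_1/|\xi|)\}$ gives \eqref{eq:S}.

The bound $\Gamma\leq\sqrt{\sigma(1+\sigma)}$ follows from \eqref{eq:energy}. So does $\int_s^{s+\theta}\|\p_zh\|\leq\sqrt\theta\,\|h(s)\|$ for $\theta\leq1$. Summing the latter over intervals of length one and using \eqref{eq:S}, we find $\Gamma(\xi,\sigma)\leq C\log(2+1/|\xi|)$. Since $\log(1+1/|k|)$ is square integrable, the first part of \eqref{eq:Lambda} follows. Summing over intervals of length $\theta$ gives $\Gamma(\xi,\sigma)\leq2\sqrt\theta$ for $|\xi|\geq\xi_\theta$. Hence $\Lambda\leq2\sqrt\theta+C_\theta|\kappa|^{-1/2}$, which proves the second part.
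\end{proof}

\subsection{Estimates in the analytic norms}

\begin{lemma}[\bf Linear estimate]\label{lem:linear}
Let $\tau(s)\geq0$ be nonincreasing and absolutely continuous on $[0,\sigma]$. Let $h$ solve $\p_sh+Ah+\kappa e^s\Phi\p_xh=F$, and set $\cN=\|h(0)\|_{\cX_{\tau(0)}}+\int_0^\sigma\|F\|_{\cX_{\tau(s)}}ds$. Then
\[
\sup_{[0,\sigma]}\|h\|_{\cX_{\tau(s)}}\leq\cN,\qquad\int_0^\sigma|\dot\tau|\,\|h\|_{\cY_{\tau(s)}}ds\leq2\cN,\qquad\int_0^\sigma\|h\|_{\cB_{\tau(s)}}ds\leq\Lambda(\kappa,\sigma)\cN,
\]
and $\|\p_zh\|_{L^2(0,\sigma;\cX_{\tau(\sigma)})}\leq\sqrt{1+\sigma}\,\cN$.
\end{lemma}

\begin{proof}
By Duhamel's formula and Minkowski's inequality, it suffices to treat a free solution which starts at a time $s'$ and has frequencies in one interval $I_j$. The first bound holds because $S_\xi$ is a contraction, and the last by \eqref{eq:energy}. For the second, let $m_j=\inf_{I_j}\jk$. On $I_j$ we have
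\[
\jk e^{\tau(s)\jk}\leq2m_je^{(\tau(s)-\tau(s'))m_j}e^{\tau(s')\jk},\qquad\text{and}\qquad\int_{s'}^\sigma|\dot\tau|\,m_je^{(\tau(s)-\tau(s'))m_j}ds\leq1.
\]
For the third, integrate first in $s$, and then apply the Cauchy--Schwarz inequality on $I_j$.
\end{proof}

\begin{lemma}[\bf Estimate for the nonlinearity]\label{lem:nonlinear}
There is a universal $C_0$ such that for all $\tau\geq0$
\[
\|N(h_1,h_2)\|_{\cX_\tau}\leq C_0\|h_1\|_{\cY_\tau}\|h_2\|_{\cB_\tau}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:w}, $e^{z^2/8}|w(z)|\leq\int_0^ze^{-(z-\bar z)^2/8}e^{\bar z^2/8}|h(\bar z)|\,d\bar z$. Young's inequality gives
\begin{equation}\label{eq:wpsi}
\|w\|+\|e^{z^2/8}w\|_{L^\infty_z}+\|\psi\|_{L^\infty_z}\leq C\|h\|.
\end{equation}
Therefore $\|\hat N(k)\|\leq C\int|k-l|\,\|\hat h_1(k-l)\|\,\|\p_z\hat h_2(l)\|\,dl$. The weight $\jk$ is subadditive, and a translation in $k$ increases the norm $\sum_j\|\cdot\|_{L^2(I_j)}$ by a factor of at most $2$. The claim follows from Minkowski's inequality.
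\end{proof}

\section{Uniqueness, existence, and decay}\label{sec:exist}

\subsection{Uniqueness}
Let $h_1,h_2$ be analytic solutions with the same datum, both with radius $2\tau_1$. Their difference $\bar h$ solves the linear equation with $F=N(\bar h,h_1)+N(h_2,\bar h)$. Define $\tau$ by $\dot\tau=-4C_0\|h_1\|_{\cB_{\tau_1}}$ and $\tau(0)=\tau_1$. As long as $\tau\geq0$, Lemmas~\ref{lem:linear} and~\ref{lem:nonlinear} give
\begin{equation}\label{eq:diff}
\int_0^\sigma\|N(\bar h,h_1)+N(h_2,\bar h)\|_{\cX_{\tau(s)}}ds\leq\Big(\frac12+C_0\Lambda(\kappa,\sigma)\sup_{[0,\sigma]}\|h_2\|_{\cY_{\tau_1}}\Big)\cN,
\end{equation}
where $\cN$ is the quantity of Lemma~\ref{lem:linear} for $\bar h$. The left side equals $\cN$. For small $\sigma$ the bracket is at most $3/4$ by \eqref{eq:Lambda}, so $\bar h=0$ on $[0,\sigma]$. A translation in $s$ only changes the value of $\kappa$, so the argument can be restarted at any time up to which $h_1=h_2$. This proves uniqueness.

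\subsection{Existence}
Let $\Pi_n$ be the projection on the frequencies $|k|\leq n$. Let $h^n$ solve \eqref{eq:h} with right side $\Pi_nN(h^n,h^n)$ and datum $\Pi_nh_0$. For functions with frequencies in $[-n,n]$ we have $\|N(h_1,h_2)\|_{L^2_x\cH}\leq C_n\|h_1\|_{L^2_x\cH}\|h_2\|_{L^2_x\cV}$. By \eqref{eq:energy} and the contraction principle, $h^n$ exists in $C_sL^2_x\cH\cap L^2_sL^2_x\cV$ as long as $\|h^n\|_{L^2_x\cH}$ stays bounded. All its analytic norms are finite, so we may solve
\[
\dot\tau_n=-4C_0\|h^n\|_{\cB_{\tau_n}},\qquad\tau_n(0)=3/2.
\]
Write $\Lambda=\Lambda(\kappa,\sigma)$. On any subinterval $[0,\sigma']$ of $[0,\sigma]$ on which $h^n$ exists and $\tau_n\geq5/4$, Lemmas~\ref{lem:linear} and~\ref{lem:nonlinear} give
\[
\cN\leq\eps+\frac14\int_0^{\sigma'}|\dot\tau_n|\,\|h^n\|_{\cY_{\tau_n}}ds\leq\eps+\frac{\cN}2.
\]
Thus $\cN\leq2\eps$, and $3/2-\tau_n\leq8C_0\eps\Lambda\leq1/8$ if $c_0$ is small. By continuity $h^n$ exists on $[0,\sigma]$ and obeys \eqref{eq:bounds}.

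For $n>m$, the difference $\bar h=h^n-h^m$ has the forcing term
\[
\Pi_n\big(N(\bar h,h^n)+N(h^m,\bar h)\big)+(\Pi_n-\Pi_m)N(h^m,h^m).
\]
We apply \eqref{eq:diff} with $h_1=h^n$, $h_2=h^m$ and $\tau_1=1$. By \eqref{eq:bounds} we have $\tau\geq3/4$, and the bracket is at most $\frac12+Cc_0\leq\frac34$. The initial difference and the last forcing term have frequencies $|k|>m$, and are bounded by $C\eps$ at radius $5/4$. They contribute at most $C\eps e^{-m/4}$ to $\cN$, so $\cN\leq C\eps e^{-m/4}$. Hence $h^n$ converges in $C([0,\sigma];\cX_{3/4})$ and $\p_zh^n$ converges in $L^2(0,\sigma;\cX_{3/4})$. The limit is an analytic solution, and obeys \eqref{eq:bounds} by Fatou's lemma. This proves Theorem~\ref{thm:exist}.

\subsection{Proof of Theorem~\ref{thm:main}(i)--(ii)}
By \eqref{eq:Lambda} we have $\Lambda(\kappa,\sigma)\leq C(1+c_*/\eps)$ in two cases: if $\sigma=\log(1+e^{c_*/\eps})$, and if $|\kappa|\geq e^{-c_*/\eps}$ and $\sigma$ is arbitrary. For small $c_*$ and $\eps_*$, the existence claims therefore follow from \eqref{eq:compare} and Theorem~\ref{thm:exist}.

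To prove \eqref{eq:decay}, set
\[
\omega_n=(1+\min\{|\kappa|,1\}e^n)^{1/2},\qquad\beta_n=\sup_{[n,n+1]}\int_\RR\|\hat h\|\,dk+\int_n^{n+1}\|h\|_{\cB_0}ds .
\]
By \eqref{eq:energy}, \eqref{eq:S} and the Cauchy--Schwarz inequality in $k$, a free solution issued from $f$ at a time $s'\leq n+1$ contributes at most $C(e^{-(n-s')}+\omega_n^{-1})\|f\|_{\cX_0}$ to $\beta_n$. By Lemma~\ref{lem:nonlinear} and \eqref{eq:bounds},
\[
\int_0^\infty\|N(h,h)\|_{\cX_0}ds\leq C\eps,\qquad\int_m^{m+1}\|N(h,h)\|_{\cX_0}ds\leq C\eps\beta_m .
\]
Duhamel's formula now gives $\beta_n\leq C\eps\omega_n^{-1}+C\eps\sum_{m\leq n}e^{-(n-m)}\beta_m$. Since $\omega_n\leq e^{(n-m)/2}\omega_m$ and $\eps$ is small, we conclude that $\beta_n\leq C\eps\omega_n^{-1}$. Together with \eqref{eq:wpsi} and $u=\jt^{-1}w$, this is \eqref{eq:decay}.\qed

\subsection{Regularity}
\begin{lemma}[\bf Analytic solutions are classical]\label{lem:reg}
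If $h_0\in H^m_x\cV$ for all $m$, then every analytic solution on $[0,\sigma]$ gives a classical solution on $[0,e^\sigma-1]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nonlinear}, $F=N(h,h)-\kappa e^s\Phi\p_xh$ lies in $L^2_sH^m_x\cH$ for all $m$. Since $A$ is self-adjoint with form domain $\cV$, the equation $\p_sh+Ah=F$ yields $h\in C_sH^m_x\cV$, with
\begin{equation}\label{eq:maxreg}
\|h\|_{C_sH^m_x\cV}\leq C_\sigma\big(\|h_0\|_{H^m_x\cV}+\|F\|_{L^2_sH^m_x\cH}\big).
\end{equation}
By $\p_zw=h-\frac z2w$ and \eqref{eq:wpsi}, we get $e^{\mu z}w\in C_sH^m_xH^2_z$ for all $\mu$ and $m$. This gives \eqref{eq:classical} and the continuity up to $t=0$. Each $\p_x^mu^P$ solves a heat equation in $(t,y)$ with a Dirichlet condition, whose right side is a polynomial in the $x$ derivatives of $u^P$, $\p_yu^P$ and $v^P$. These are bounded, and the usual parabolic bootstrap, applied to all $m$ at once, gives smoothness for $t>0$ up to $y=0$.
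\end{proof}

\section{Blowup}\label{sec:blowup}

In this section we prove Theorem~\ref{thm:blowup}. Assume that a classical solution exists on $[0,T]$. We put
\[
\gamma=T^{-10},\qquad\bt=t+t_0,
\]
where $t_0\in(0,1]$ depends only on $K$ and is fixed in Lemma~\ref{lem:init}. Constants denoted by $C,C_i,c_i$ depend only on $K$. They do not depend on $C_K$, which is chosen last. Since $T^{-1/2}\leq2\eps/C_K$, we may assume that $T^{-1/2}$ is as small a multiple of $\eps$ as we wish.

\subsection{Maximum principles}
We pass to the frame of the outer flow, and set
\[
U=u^P(t,x+\kappa t,y)-\kappa,\qquad V=v^P(t,x+\kappa t,y),\qquad\Omega=\p_yU,\qquad\cP=\p_t+U\p_x+V\p_y-\p_y^2.
\]
Then $\cP U=\cP\Omega=0$ and $\p_xU+\p_yV=0$. At $y=0$ we have $U=|\kappa|\leq\gamma$ and $V=\p_y\Omega=0$. By \eqref{eq:classical}, $V$ and $\p_xU$ are bounded, and $U,\Omega$ decay exponentially in $y$. These bounds will be used only qualitatively.

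For $-\gamma T<x_0\leq0$ let $\Sigma_t=(-1+\gamma t,x_0)\times(0,\infty)$, and define the outflow of a density $F$ by
\[
\cO[F]=\int_0^\infty(\gamma-U)F\big|_{x=-1+\gamma t}\,dy+\int_0^\infty UF\big|_{x=x_0}\,dy.
\]
If $\p_tF+\p_x(UF)+\p_yQ=R$, then, in the time-integrated sense,
\begin{equation}\label{eq:balance}
\frac d{dt}\int_{\Sigma_t}F+\cO[F]=\int_{\Sigma_t}R+\int_{-1+\gamma t}^{x_0}Q|_{y=0}\,dx.
\end{equation}
To justify \eqref{eq:balance} we integrate over $y_1<y<y_2$, average over $y_2\in[n,n+1]$, and let $y_1\to0$ and $n\to\infty$. In each application below $F$ is integrable, and $R$ has a sign up to integrable terms. For large $y$, the flux $Q$ is the sum of an integrable function and the $y$ derivative of a function which tends to zero.

\begin{lemma}[\bf Pointwise bounds]\label{lem:max}
The following hold for $0<t\leq T$.
\begin{itemize}
\item[(i)] $|U|\leq1$ and $|\Omega|\leq1$.
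\item[(ii)] $U>0$ on $\Sigma$. If $\kappa=0$, then $\Omega(t,x,0)>0$ for $-1<x<0$.
\item[(iii)] $U\leq\gamma$ on the lines $x=\gamma t$ and $x=-1+\gamma t$.
\item[(iv)] $\Omega\geq-K(t)(1+y)U$ for $-1+\gamma t\leq x\leq0$, where $K(t)=K\exp(t\|V\|_{L^\infty})$.
\end{itemize}
In particular, both weights in $\cO$ are nonnegative.
\end{lemma}

\begin{proof}
Part (i) is the maximum principle for $\cP$. For constants $x_1$ and $b$, the function $f(t,y)=U(t,x_1+bt,y)-b$ solves the linear equation
\begin{equation}\label{eq:line}
\p_tf+(\p_xU)f+V\p_yf-\p_y^2f=0,
\end{equation}
which has bounded coefficients. Taking $b=\gamma$ gives (iii). Taking $b=0$, and using the strong maximum principle and Hopf's lemma, gives (ii).

For (iv) let $\phi=\Omega+K(t)(1+y)U$. Where $U\geq0$ we have
\[
\cP\phi=-2K(t)\phi+\big(K'(t)+2K(t)^2\big)(1+y)U+K(t)VU\geq-2K(t)\phi.
\]
At the wall, $\p_y\phi=K(t)\phi+(K(t)-K(t)^2)U\leq K(t)\phi$. Hence the negative part obeys $\cP(\phi_-^3)\leq0$, and its flux at the wall is $3\phi_-^2\p_y\phi\leq0$. By \eqref{eq:balance} with $x_0=0$, the integral of $\phi_-^3$ over $\Sigma_t$ is nonincreasing. It vanishes at $t=0$ by (b).
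\end{proof}

From now on $x_0<0$, and we consider only $t\leq T-1$, so that $\bt\leq T$.

\subsection{The spreading of the layer}
The next bound limits the volume occupied by slow fluid.

\begin{lemma}[\bf Spreading estimate]\label{lem:spread}
Let $q=1/8$. For every $x_0\in(-\gamma T,0)$,
\[
\int_{\Sigma_t}U^q\leq C\bt^{3/4},\qquad\int_0^{T-1}\cO[U^q]\,dt\leq CT^{3/4}.
\]
\end{lemma}

\begin{proof}
Define
\[
p=\frac\Omega U,\qquad P=\sqrt{q(1-q)\bt}\;p,\qquad G(P)=\big(\tfrac12-P\big)_+^2,\qquad\chi(t,p)=G(P),\qquad F=U^q\chi.
\]
By Lemma~\ref{lem:max}(iv), $F\leq CK(t)^2\bt(1+y)^2U^q$. So $F$ is integrable, and $\limsup_{t\to0}\int_{\Sigma_t}F\leq C$ by (a). The function $G$ is $C^{1,1}$, which suffices for the chain rule below. From $\cP U^q=q(1-q)U^qp^2$ and $\cP p=2p\,\p_yp$ we get
\[
\cP F=U^q\Big(q(1-q)p^2\chi+\chi_t+2(1-q)p\chi_p\,\p_yp-\chi_{pp}(\p_yp)^2\Big).
\]
Let $\varrho=p\chi+\int_p^\infty\chi$. Then $\varrho_p=p\chi_p$, so $U^qp\chi_p\p_yp=\p_y(U^q\varrho)-qU^qp\varrho$. Since $\chi_{pp}\geq0$,
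\[
\cP F-2(1-q)\p_y(U^q\varrho)\leq\frac{U^q}{\bt}\Big(\frac12PG'-P^2G-2P\int_P^\infty G\Big).
\]
The bracket is nonpositive for $P\geq0$. For $P=-r<0$ it equals
\[
\Big(\frac{2r}{1+2r}+\frac{r(1-r)}3\Big)G\leq\frac34G.
\]
Indeed, the two terms are at most $\frac23$ and $\frac1{12}$ for $r\leq1$, and their sum is decreasing for $r\geq1$.

The vertical flux is $Q=VF-\p_yF-2(1-q)U^q\varrho$. If $\kappa=0$, it vanishes near the wall by Lemma~\ref{lem:max}(ii). If $\kappa\neq0$, then $\p_yp=-p^2$ at the wall, and there $Q$ is a positive multiple of
\[
-(2-q)PG+P^2G'-2(1-q)\int_P^\infty G.
\]
This is nonpositive for $P\geq0$. For $P=-r<0$ and $b=\frac12+r$ it equals $b\big((2-q)rb-2r^2-\frac23(1-q)b^2\big)$, which is negative because $(2-q)^2<\frac{16}3(1-q)$. Thus \eqref{eq:balance} gives
\[
\frac d{dt}\Big(\bt^{-3/4}\int_{\Sigma_t}F\Big)+\bt^{-3/4}\cO[F]\leq0.
\]
Finally, $G(P)\geq\frac14-P$. For each of the weights $\beta(U)=1$, $U$ and $\gamma-U$ we have
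\[
\int_0^\infty\beta(U)U^qp\,dy=-\int_0^{|\kappa|}\beta(\eta)\eta^{q-1}d\eta\leq0.
\]
Hence $\int_{\Sigma_t}F\geq\frac14\int_{\Sigma_t}U^q$ and $\cO[F]\geq\frac14\cO[U^q]$, and the lemma follows.
\end{proof}

\subsection{Confinement and the decay of the momentum}

\begin{lemma}[\bf Small outflow and decay]\label{lem:flux}
There is $x_0\in(-\gamma T,0)$ such that
\begin{equation}\label{eq:flux}
\int_0^{T-1}\cO[U]\,dt\leq\frac CT,\qquad\int_0^{T-1}\bt^{-19/20}\int_{\Sigma_t}U\,dt\leq C.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y(t,X,y)=(U(t,X+\gamma t,y)-\gamma)_+$ for $X\in[-1,0]$. It vanishes at the wall, and at $X=-1$ and $X=0$ by Lemma~\ref{lem:max}(iii). If $F$ is convex, $C^2$, and zero on $(-\infty,\gamma]$, then in the coordinates $(t,X)$
\begin{equation}\label{eq:renorm}
\p_t\int_0^\infty F(U)\,dy+\p_X\int_0^\infty YF(U)\,dy=-\int_0^\infty F''(U)\Omega^2dy.
\end{equation}
Integrate over $[0,T]\times[-1,X]$, and let $F$ increase to $(U-\gamma)_+$. This gives the virial bound
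\begin{equation}\label{eq:Y2}
\int_0^T\!\!\int_0^\infty Y^2(t,X,y)\,dy\,dt\leq\int_\Sigma U_0\leq1\qquad\text{for every }X\in[-1,0].
\end{equation}
Next take $F=(U-\gamma)_+^4$, and integrate \eqref{eq:renorm} over $[0,t_1]\times[X,0]$. As $Y\leq1$ and $|\Omega|\leq1$,
\[
\int_0^{t_1}\!\!\int_0^\infty Y^5(t,X,y)\,dy\,dt\leq\int_X^0\!\!\int_0^\infty Y^2(t_1)+12\int_0^{t_1}\!\!\int_X^0\!\!\int_0^\infty Y^2.
\]
Averaging over $t_1\in[T-1,T]$ and using \eqref{eq:Y2}, we get $\int_0^{T-1}\int Y^5(t,X,y)\,dy\,dt\leq13|X|$. If $x\in(-\gamma T,0)$, then $X=x-\gamma t\in(-2\gamma T,0)$. By Fubini's theorem we can therefore choose $x_0\in(-\gamma T,0)$ with
\[
\int_0^{T-1}\!\!\int_0^\infty(U-\gamma)_+^5\big|_{x=x_0}\,dy\,dt\leq26\gamma T.
\]

Let $\lambda\geq2\gamma$. Where $0\leq U\leq\lambda$ we have $U\leq\lambda^{7/8}U^{1/8}$, and where $U>\lambda$ we have $U\leq2(U-\gamma)$. The second case does not occur on the line $x=-1+\gamma t$. With $\lambda=T^{-5/2}$, Lemma~\ref{lem:spread} gives
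\[
\int_0^{T-1}\cO[U]\,dt\leq C\lambda^{7/8}T^{3/4}+C\lambda^{-3}\gamma T\leq C/T.
\]
With $\lambda=\bt^{-19/20}$ it gives
\[
\bt^{-19/20}\int_{\Sigma_t}U\leq\lambda^{15/8}\int_{\Sigma_t}U^{1/8}+4\int_{\Sigma_t}(U-\gamma)_+^2\leq C\bt^{-33/32}+4\int_{-1}^0\!\int_0^\infty Y^2.
\]
By \eqref{eq:Y2}, the time integral of the right side is at most $C$.
\end{proof}

We fix this $x_0$. The remaining steps show that the second bound in \eqref{eq:flux} fails.

\subsection{The entropy}
In the rest of this section we use the variables
\[
s=\log\bt\in[s_0,S],\qquad z=y/\bt^{1/2},\qquad W=\bt\,U,\qquad B=\bt^{1/2}V-z/2,
\]
where $s_0=\log t_0$ and $S=\log(T-1+t_0)\geq C_K/\eps-1$. We write $\iint$ for the integral in $dx\,dz$ over $\Sigma_t$. The operator $\cQ=\bt\,\cP=\p_s+W\p_x+B\p_z-\p_z^2$ satisfies $\cQ W=W$ and $\cQ W_z=\frac32W_z$. Since $W_x+B_z=-\frac12$, every function $F$ obeys
\begin{equation}\label{eq:div}
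\p_sF+\p_x(WF)+\p_z(BF-F_z)=\cQ F-\tfrac12F.
\end{equation}
Formula \eqref{eq:balance} holds in these variables, with the outflow $\widetilde\cO$ whose weights are $\gamma\bt-W$ and $W$. Let $M(s)=\iint W=\bt^{1/2}\int_{\Sigma_t}U$. Since $\widetilde\cO[W]=\bt^{3/2}\cO[U]$, the bounds \eqref{eq:flux} imply
\begin{equation}\label{eq:flux2}
\int_{s_0}^S\widetilde\cO[W]\,ds\leq CT^{-1/2},\qquad\int_{s_0}^Se^{-9s/20}M(s)\,ds\leq C.
\end{equation}

For $W>0$ we define the entropy density
\begin{equation}\label{eq:H}
H(W,W_z)=\min_{\zeta>0}\Big\{\Big(\zeta+\frac2\zeta\Big)W+2W_z\log\frac\zeta{\sqrt2}\Big\}.
\end{equation}
From now on $\zeta$ denotes the minimizer, and we set
\[
\ell=\log\frac\zeta{\sqrt2},\qquad\delta=\frac{1-\zeta_z}\zeta,\qquad\text{so that}\qquad\frac{W_z}W=\frac1\zeta-\frac\zeta2=-\sqrt2\sinh\ell.
\]
For the dipole $W=ze^{-z^2/4}$ we have $\zeta=z$ and $\delta=0$. Choosing $\zeta=\sqrt2$ in \eqref{eq:H}, and using $|\ell|\leq2(|W_z|/W)^{1/2}$, we find
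\begin{equation}\label{eq:Hbounds}
2W-4|W_z|^{3/2}W^{-1/2}\leq H\leq3W.
\end{equation}

\begin{lemma}[\bf Entropy identities]\label{lem:identity}
We have
\begin{gather}
\p_sH+\p_x(WH)+\p_z\Big(BH+W(e^{2\ell}+1-2\ell)-2\ell W_{zz}\Big)=W\Big(\zeta+\frac2\zeta\Big)\delta^2,\label{eq:ent}\\
WH=\p_z(W^2\ell)+W^2\Big(\zeta+\frac1\zeta+\delta\Big).\label{eq:WH}
\end{gather}
\end{lemma}

\begin{proof}
The partial derivatives of $H$ in its two arguments are $\zeta+2/\zeta$ and $2\ell$. With $p=W_z/W$ we have
\[
\p_z\Big(\zeta+\frac2\zeta\Big)=-\frac{2p\,\zeta_z}\zeta,\qquad W_{zz}=W(p^2+p_z),\qquad p_z=-\Big(\frac1{\zeta^2}+\frac12\Big)\zeta_z .
\]
By the chain rule,
\begin{align*}
\cQ H-\tfrac12H&=W\Big(\frac\zeta2+\frac1\zeta\Big)+2W_z\ell-W_z\,\p_z\Big(\zeta+\frac2\zeta\Big)-2\ell_zW_{zz}\\
&=W\Big(\frac\zeta2+\frac1\zeta\Big)+2W_z\ell+W\Big(\frac1\zeta+\frac2{\zeta^3}\Big)\zeta_z^2.
\end{align*}
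The function $Z=W(2\ell-1-2/\zeta^2)$ satisfies
\[
Z_z=2W_z\ell+W\Big(\frac\zeta2-\frac2{\zeta^3}\Big)+2W\Big(\frac1\zeta+\frac2{\zeta^3}\Big)\zeta_z.
\]
Subtracting gives $\cQ H-\frac12H-Z_z=W(\frac1\zeta+\frac2{\zeta^3})(1-\zeta_z)^2$. Moreover $H_z=W(2/\zeta^2-\zeta^2/2)+2\ell W_{zz}$, so that $-H_z-Z=W(e^{2\ell}+1-2\ell)-2\ell W_{zz}$. Now \eqref{eq:ent} follows from \eqref{eq:div}. For \eqref{eq:WH}, note that $2WW_z\ell=\p_z(W^2\ell)-W^2\zeta_z/\zeta$.
\end{proof}

Define
\[
\Xi=e^{x/2}H-\frac1{16}e^{-x}W^2,\qquad J(s)=\iint\Xi,\qquad E(s)=\iint\Big(W\Big(\zeta+\frac2\zeta\Big)\delta^2+W^2+W_z^2\Big).
\]
By \eqref{eq:Hbounds} we have $\Xi\leq3W$, and so $J\leq3M$.

\begin{lemma}[\bf Growth of the entropy]\label{lem:growth}
For $s_0<s'<s\leq S$,
\begin{equation}\label{eq:J}
J(s)\geq J(s')+\frac18\int_{s'}^sE\,d\bar s-CT^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:div}, $\p_sW^2+\p_xW^3+\p_z(BW^2-2WW_z)=\frac32W^2-2W_z^2$. Combining this with Lemma~\ref{lem:identity}, we obtain $\p_s\Xi+\p_x(W\Xi)+\p_zQ=R$, where
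\begin{align*}
Q&=B\,\Xi+e^{x/2}\Big(W\big(e^{2\ell}+1-2\ell-\tfrac12W\ell\big)-2\ell W_{zz}\Big)+\tfrac18e^{-x}WW_z,\\
R&=e^{x/2}\Big(W\big(\zeta+\tfrac2\zeta\big)\delta^2+\tfrac12W^2\big(\zeta+\tfrac1\zeta+\delta\big)\Big)+\tfrac1{16}e^{-x}\Big(W^3+2W_z^2-\tfrac32W^2\Big).
\end{align*}
We have $\frac12W^2|\delta|\leq\frac12W(\zeta+\frac2\zeta)\delta^2+\frac1{16}W^3$ and $\zeta+\frac1\zeta\geq2$. On $-1\leq x\leq0$ we also have $\frac12\leq e^{x/2}\leq1\leq e^{-x}$ and $e^{x/2}-\frac3{32}e^{-x}\geq\frac18$. Therefore
\[
R\geq\tfrac18\Big(W\big(\zeta+\tfrac2\zeta\big)\delta^2+W^2+W_z^2\Big).
\]

We check that \eqref{eq:balance} applies on $[s',s]$; the constants in this paragraph may depend on the solution and on $s'$. The variable $x$ stays in a compact subset of $(-1,0)$. By Lemma~\ref{lem:max}(ii) and (iv), $W$ is bounded below by a multiple of $\min\{z,1\}e^{-Cz^2}$, and $\zeta\leq C(1+z)$. Hence $|\ell|\leq C(1+z^2+|\log z|)$. By \eqref{eq:classical}, both $\Xi$ and $Q$ are integrable in $z$.

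Consider the flux at the wall. If $\kappa=0$, then $B$, $W$, $W_{zz}$ and $\zeta$ are $O(z)$, so $Q\to0$ as $z\to0$. If $\kappa\neq0$, then at the wall $B=W_{zz}=0$, $W\leq\gamma\bt\leq1$ and $|W_z|\leq\bt^{3/2}$. Since $e^{2\ell}+1-2\ell-\frac12W\ell\geq0$ for $0\leq W\leq1$, we get $Q\geq-\gamma\bt^{5/2}$. The integral of $\gamma\bt^{5/2}$ in $s$ is at most $T^{-1/2}$. Lastly, $\widetilde\cO[\Xi]\leq3\widetilde\cO[W]$, and \eqref{eq:J} follows from \eqref{eq:flux2}.
\end{proof}

\begin{lemma}[\bf Coercivity]\label{lem:coercive}
For every $\theta\in(0,1]$ and a.e.~$s$,
\begin{equation}\label{eq:coercive}
\int_{-1+\gamma t}^{x_0}W_z|_{z=0}\,dx\leq\theta E+C_\theta,\qquad M\leq C(E+E^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$, and let $\rho=W/\zeta=\frac12\big(W_z+(W_z^2+2W^2)^{1/2}\big)$. Then
\[
W_z\leq\rho\leq|W_z|+W,\qquad\rho_z=\rho\delta-\frac W2,\qquad\cD:=\int_0^\infty W\Big(\zeta+\frac2\zeta\Big)\delta^2dz=\int_0^\infty\rho(2+\zeta^2)\delta^2dz.
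\]
We may assume $\cD<\infty$. By Young's inequality,
\begin{equation}\label{eq:rho0}
\rho(0)\leq\int_0^1(\rho+|\rho_z|)\,dz\leq\frac\theta2\cD+C_\theta\|W\|_{H^1_z}.
\end{equation}
Integration in $x$ gives the first bound. For the second, let $b(\zeta)=1+e^{-\zeta}$. Since $\zeta_z=1-\zeta\delta$,
\[
\p_z(\rho b)=-\rho\Big(\frac\zeta2b-b'\Big)+\rho(b-\zeta b')\delta,\qquad\frac\zeta2b-b'\geq\frac{1+\zeta}4,\qquad1\leq b-\zeta b'\leq2.
\]
Integrating in $z$, we obtain
\[
\frac14\int(\rho+W)\leq2\rho(0)+2\int\rho|\delta|\leq2\rho(0)+\frac14\int\rho+2\cD.
\]
Thus $\int W\,dz\leq8\rho(0)+8\cD$. We conclude by \eqref{eq:rho0} with $\theta=1$ and integration in $x$.
\end{proof}

\begin{lemma}[\bf The initial entropy]\label{lem:init}
If $t_0=t_0(K)$ is small enough, then $\liminf_{s\to s_0}J(s)\geq2c_1\eps$ for some $c_1>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:Hbounds},
\[
J\geq\bt^{1/2}\int_{\Sigma_t}U-4\bt^{5/4}\int_{\Sigma_t}|\Omega|^{3/2}U^{-1/2}-\bt^{3/2}\int_{\Sigma_t}U^2.
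\]
We have $\int\Omega U^{-1/2}dy=-2|\kappa|^{1/2}\leq0$. So Lemma~\ref{lem:max}(iv) gives
\[
\int_0^\infty|\Omega|U^{-1/2}dy\leq2\int_0^\infty\Omega_-U^{-1/2}dy\leq2K(t)\int_0^\infty(1+y)U^{1/2}dy.
\]
We bound the remaining factor $|\Omega|^{1/2}$ by its supremum in $y$, and let $t\to0$. By dominated convergence, (a) and (b),
\[
\liminf_{s\to s_0}J\geq t_0^{1/2}\Big(\frac\eps K-\gamma T\Big)-48K^2t_0^{5/4}\eps-Kt_0^{3/2}\eps.
\]
Since $\gamma T\leq\eps/(2K)$ for large $C_K$, the claim follows.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:blowup}}
We first show that $J$ becomes large. Let $\mathcal A(s)=c_1\eps+\frac18\int_{s_0}^sE$. For large $C_K$, Lemmas~\ref{lem:growth}, \ref{lem:coercive} and~\ref{lem:init} give
\[
\mathcal A\leq J\leq3M\leq C(E+E^{1/2}),\qquad\text{and hence}\qquad\mathcal A'\geq c_2\min\{\mathcal A^2,\mathcal A\}.
\]
Consequently, for every $L\geq1$ we have
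\begin{equation}\label{eq:stage1}
J(s)\geq L\qquad\text{for }\ C/\eps+C\log L\leq s\leq S.
\end{equation}

We next show that from then on $M$ grows at almost the rate $1/2$. By \eqref{eq:div} we have $\p_sW+\p_xW^2+\p_z(BW-W_z)=\frac12W$. Using \eqref{eq:flux2}, and \eqref{eq:coercive} with $\theta=1/576$, we get
\[
M(s)\geq M(s')+\int_{s'}^s\Big(\frac12M-\frac1{576}E-C_1\Big)d\bar s-CT^{-1/2}.
\]
Add $1/72$ times \eqref{eq:J}. The function $\mathcal M=M+J/72$ satisfies $\mathcal M\leq\frac{25}{24}M$, and so
\[
\mathcal M(s)\geq\mathcal M(s')-1+\int_{s'}^s\Big(\frac{12}{25}\mathcal M-C_1\Big)d\bar s.
\]
By \eqref{eq:stage1}, if $C_K$ is large there is $s_1\leq C/\eps$, with $s_0<s_1\leq S-1$, such that $\mathcal M(s_1)\geq2+3C_1$. Gr\"onwall's inequality then gives
\[
\frac{25}{24}M(s)\geq\mathcal M(s)\geq e^{12(s-s_1)/25}\qquad\text{for }s_1\leq s\leq S.
\]
We insert this bound on $[S-1,S]$ in the second inequality of \eqref{eq:flux2}. Since $\frac{12}{25}-\frac9{20}=\frac3{100}$, we obtain $S\leq16s_1+C\leq C/\eps$. But $S\geq C_K/\eps-1$, and $C$ does not depend on $C_K$. This is a contradiction for large $C_K$.\qed

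\section{Small data which blow up}\label{sec:appl}

Throughout this section $f_*(x)=(x^3-x)e^{-x^2}$. This function is odd, is positive on $(-1,0)$, and has simple zeros at $-1$ and $0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
For the datum \eqref{eq:datum} we have $g_0=a_*\eps f_*(x)e^{-y^2/4}$. Its $X_{2,1/2}$ norm is at most $\eps$ if $a_*$ is small. The symmetry $u^P\mapsto-u^P(t,-x,y)$ changes the sign of $\kappa$ and fixes $u_0$, so we may assume $\kappa\leq0$. Then
\[
U_0=|\kappa|\big(1-\erf(y/2)\big)+a_*\eps f_*(x)\,ye^{-y^2/4}.
\]
On $\Sigma$ both terms are nonnegative, and both satisfy $\p_yU\geq-C(1+y)U$. If $|\kappa|\leq\eps\leq\eps_*$, then (a) and (b) hold with a universal $K$, and with $a$ a constant multiple of $\eps$. On the lines $x=-1$ and $x=0$ we have $U_0\leq|\kappa|$. So Theorem~\ref{thm:blowup} applies once $C_*\geq10C_K$. By Lemma~\ref{lem:reg}, $T_*\leq\exp(C_K/\eps)$.
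\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) If $u^P$ were a global classical solution, so would be $L^{-1}u^P(t,L(x+\frac12),y)$. For large $L$ its datum satisfies (a) and (b) with a universal $K$, with $\eps=\|f\|_{L^1}L^{-2}$ and $a(x)=CL^{-1}f(L(x+\frac12))$. Condition (c) holds for large $L$ because $L^{-2}\log f(\pm L/2)\to-\infty$. This contradicts Theorem~\ref{thm:blowup}.

(ii) The mean is zero since $\int_0^\infty y^3e^{-y^2/4}dy=8$ and $\int_0^\infty ye^{-y^2/4}dy=2$. For small $\eps$ the analytic solution exists for $t\leq5$. We show that $u^P(5)$ satisfies the hypotheses of Theorem~\ref{thm:blowup} with a universal $K$. With $z=y/\jt^{1/2}$, the solution of the heat equation with the given datum is $\eps f_*(x)\bar u(t,y)$, where
\[
\bar u=\jt^{-1}\Big(2z+\jt^{-1}(z^3-6z)\Big)e^{-z^2/4}.
\]
Thus $\bar u>0$ for $y\geq6$ and $t\leq5$, and $\bar u(5,y)=\frac16(z+\frac16z^3)e^{-z^2/4}$.

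By \eqref{eq:bounds} and Lemma~\ref{lem:nonlinear}, $N(h,h)$ is $O(\eps^2)$ in $L^2_sH^m_x\cH$ for $t\leq5$. By \eqref{eq:maxreg}, the remainder $r=u^P-\eps f_*\bar u$ obeys $|\p_x^m\p_y^jr|\leq C\eps^2e^{-y}$ for $m,j\leq1$. This gives (a). By \eqref{eq:line}, $u^P$ vanishes on the lines $x=-1$ and $x=0$, which gives (c). Hence $r$ vanishes on these lines too, as well as at the wall. So on $\Sigma$ we have $|\p_yr|\leq C\eps^2f_*(x)$ and $|r|\leq C\eps^2f_*(x)y$.

It follows that for small $\eps$ and $-1<x<0$ the inequalities
\[
u^P>0,\qquad\p_yu^P\geq-K(1+y)u^P
\]
hold, with a universal $K$, on $\{t=5,\ 0<y\leq6\}$, on $\{t\leq5,\ y=6\}$ and on $\{t=0,\ y\geq6\}$. We repeat the proof of Lemma~\ref{lem:max}(ii) and (iv) in the region $y>6$, with $\gamma=0$. There is no flux of $\phi_-^3$ through $y=6$, because $\phi\geq0$ there. Since $\|v^P\|_{L^\infty}\leq C\eps$, both inequalities hold at $t=5$ on all of $\Sigma$, with $2K$ in place of $K$. Finally $\int_\Sigma u^P(5)$ is bounded below by a multiple of $\eps$. This gives (b), and Theorem~\ref{thm:blowup} applies from the time $t=5$.
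\end{proof}

\end{document}
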